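# Neutral clusters and homology stability

Claude

*Autonomous unpublished manuscript*

**Abstract.** The configuration-section spaces of a bundle over a surface parametrise particles together with a field defined away from them. The charge of a particle is a conjugacy class in the monodromy group. Homological stability is known when this class is a single element and, for Hurwitz spaces, when it is finite.

We prove homological stability for infinite classes, with $\mathbb Z$ coefficients and in a linear range. It holds whenever the monodromy group is virtually polycyclic and the charges admit a neutral combination. We identify the stable homology of the corresponding Hurwitz spaces, and show that stability fails for hyperbolic groups and mapping class groups. For finite groups, the method gives a short geometric proof of the stability theorem of Landesman and Levy, with an explicit range.

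## 1. Introduction

Particles on a surface interact through the field around them: carrying one particle round another conjugates the monodromy of the first by that of the second. The *configuration-section spaces* of Palmer and Tillmann [PT21] are the moduli spaces of such systems. They include the Hurwitz spaces, whose homological stability underlies the results of [EVW16, LL25a] on the arithmetic statistics of function fields. Stability is proved in [PT21] when conjugation leaves the charge fixed, and in [EVW16, LL25a] for Hurwitz spaces in which it has finite orbits. This paper treats infinite orbits.

In outline, the spaces are as follows. Let $M$ be a compact, connected, oriented surface with non-empty boundary, let $\xi\colon E\to M$ be a bundle with connected fibre $X$, and put $G=\pi_1(E)$. A section of $\xi$ defined away from a finite set $z\subset\mathring M$ has a monodromy homomorphism $\pi_1(M\smallsetminus z)\to G$. The *charge* of a point of $z$ is the conjugacy class of the monodromy around it. Fix distinct conjugacy classes $c_1,\dots,c_r$ of $G$ contained in $\pi_1(X)$, with union $c$. For $\mathbf n=(n_1,\dots,n_r)$, a point of
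$$\mathrm C\Gamma^{\mathrm{tr}}_{\mathbf n}(M;\xi)$$
is a configuration with a section on its complement, whose monodromy acts transitively on each $c_j$, and which has exactly $n_j$ particles of charge $c_j$. There may be any number of particles of other charges. See §2 for details.

**Hurwitz spaces.** Suppose that $M=D^2$, that $E=D^2\times BG$ and that $c$ generates $G$. If every $n_j\geq1$, the components with no other particles form the *connected Hurwitz space* $\mathrm{CHur}^c_{G,\mathbf n}$. This is the homotopy quotient, by the braid group, of the set of generating tuples with $n_j$ entries in $c_j$. When $c$ is infinite, it is a covering of configuration space with infinitely many sheets.

**Homological stability.** Write $\bar G$ for the group of permutations of $c$ induced by conjugation. A finite sequence of elements of $c$ is *neutral* if it meets every $c_j$ and its product acts trivially on $c$.

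**Theorem A** (Theorem 6.1). *Suppose that $\bar G$ is virtually polycyclic and that a neutral sequence exists. There is a constant $\lambda$, depending only on $(G,c)$, such that for each $x\in c_j$ the stabilisation map*
$$\mathrm C\Gamma^{\mathrm{tr}}_{\mathbf n}(M;\xi)\longrightarrow \mathrm C\Gamma^{\mathrm{tr}}_{\mathbf n+\mathbf e_j}(M;\xi),$$
*which adds a particle with monodromy $x$, induces an isomorphism on $H_i(-;\mathbb Z)$ whenever $\min\mathbf n\geq\lambda(i+2)$. If $c$ is one finite class, whose elements have order $m$ in $\bar G$, one may take $\lambda=2m|c|+3$.*

**Example 1.1.** Let $\xi$ be trivial and let $\pi_1(X)$ be virtually polycyclic: for instance crystallographic, finitely generated nilpotent, or a lattice in a solvable Lie group. Theorem A then applies to:

- any charge of finite order, with $r=1$;
- any charge at all, together with its inverse;
- the charges of any field on a punctured sphere.

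The last case covers every collection of classes for which the Hurwitz space of the projective line is non-empty.

**Example 1.2** (*Relation with earlier results*). The case $|c|=1$ is, for oriented surfaces, Theorem A of [PT21], which has a better range and holds in all dimensions.

For Hurwitz spaces of finite groups, rational stability was proved in [EVW16] under a non-splitting hypothesis. Landesman and Levy proved integral stability for all finite racks [LL25a, Theorem 1.4.1]; see also [LL25b]. Their argument uses a Koszul complex with one generator for each element of $c$, and an induction over subracks, so it needs $c$ to be finite. For transpositions in $S_d$, the effective bound that they record in low degrees grows like $2^{\binom d2}$, whereas Theorem A gives $\lambda=2d(d-1)+3$.

Ma [Ma26] has obtained explicit *rational* ranges for finite racks, which in his examples are better than ours. We know of no earlier theorem giving stability in all degrees for infinite $c$.

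**Example 1.3** (*Cohen–Lenstra groups*). Let $G=A\rtimes\{\pm1\}$, where $A$ is abelian of odd order with $d$ generators, and let $c$ be the class of involutions. Then we may take $\lambda=4d+17$, whatever the order of $A$ (Remark 6.3).

**The stable homology.** Let $Bc$ be the rack space of $c$, and let $\Omega_{\mathbf n}Bc$ be the space of its loops of multidegree $\mathbf n$.

**Theorem B** (Theorem 6.4). *Let $G$ be virtually polycyclic and generated by $c$, and suppose that some sequence meeting every $c_j$ has product $1$. If $\min\mathbf n\geq\lambda(i+2)$, then*
$$H_i(\mathrm{CHur}^c_{G,\mathbf n};\mathbb Z)\cong H_i(\Omega_{\mathbf n}Bc;\mathbb Z),$$
*and each component of $\mathrm{CHur}^c_{G,\mathbf n}$ has finitely generated $H_i$.*

In degree zero, this is the Conway–Parker theorem for polycyclic groups. In higher degrees the answer differs from the finite case. For a finite group and a single class, each component is stably a rational homology circle [LL25a, Theorem 1.4.2]. For the wallpaper group $p6$, one obtains instead the rational homology of $\Omega^2_0(S^2\vee S^2)$ (Example 6.5).

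**Failure of stability.** Some hypothesis on the group is necessary. An unbounded quasimorphism obstructs stability already in degree zero (Proposition 6.6). This rules out non-elementary hyperbolic groups generated by a class of finite order, and mapping class groups with the class of non-separating Dehn twists.

**The method.** We prove that the complex of arcs *with prescribed monodromy* is highly acyclic. A disc whose boundary monodromy acts trivially on $c$ is invisible to the other particles. It may therefore be pushed around the surface until it supplies an arc with any desired monodromy. We show that such discs are abundant by descending a polycyclic series.

Several ideas come from elsewhere. Blocks with trivial product appear in the Conway–Parker argument [FV91]. Our discs are modelled on the vanishing subsurfaces with which Putman [Put23] proved genus stability for partial Torelli groups; compare also [HV17]. The production of elementary matrices by braids in §6 is related to [Ven14], and the way we use them goes back to Bass [Bas64].

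**Outline.** Section 2 fixes definitions. Section 3 introduces the arc complexes and proves two general lemmas. In section 4 we show that their acyclicity passes from a quotient of $G$ to $G$, under a purely algebraic hypothesis. Section 5 deduces stability from acyclicity. In section 6 we verify the algebraic hypothesis and prove the main theorems.

## 2. Configuration-section spaces and words

**Notation 2.1.** Let $M$ and $\xi\colon E\to M$ be as above, with fibre a connected CW-complex $X$. Choose an interval $D\subset\partial M$ with centre $*$, a trivialisation of $\xi$ over $D$, and a basepoint of $X$. Put $G=\pi_1(E)$. Since $M$ is aspherical, $\pi_1(X)$ is a normal subgroup of $G$.

**Definition 2.2** (*Transitive configuration-sections*). Following [PT21, §3], consider the space of pairs $(z,s)$, where $z\subset\mathring M$ is finite and $s$ is a section of $\xi$ over $M\smallsetminus z$ that is constant at the basepoint on $D$. It fibres over the space of configurations.

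We call $(z,s)$ *transitive* if the image of $s_*\colon\pi_1(M\smallsetminus z,*)\to G$ acts transitively on each $c_j$. The space $\mathrm C\Gamma^{\mathrm{tr}}_{\mathbf n}(M;\xi)$ consists of the transitive pairs for which exactly $n_j$ points of $z$ have a positively oriented meridian mapping into $c_j$, for each $j$. It is a union of path-components.

We will pass to quotients of $G$, in which distinct classes may become equal. From now on we therefore allow repetitions among $c_1,\dots,c_r$, and regard $c$ as their *disjoint* union. Elements of $c_j$ have *type* $j$.

**Definition 2.3** (*Words*). A *word* $w$ is a finite sequence in $c$, and $|w|\in G$ is its product. *Subwords* are always consecutive. *Hurwitz equivalence* is generated by the moves $(g,h)\mapsto(ghg^{-1},g)$ on adjacent entries, which carry types along with them.

We use two consequences of these moves. First, a subword $v$ may *pass over* an adjacent subword $v'$, in either direction. This leaves $v$ unchanged and conjugates $v'$ by $|v|^{\pm1}$. We also say that $v'$ *passes under* $v$. Second, a full twist, or its inverse, conjugates a subword $v$ by $|v|^{\pm1}$.

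**Definition 2.4** (*Screening*). A word is *screened* if it is Hurwitz equivalent to a word with a neutral subword whose deletion does not change the group of permutations of $c$ generated by the entries.

Let $A$ be a normal subgroup of $G$, and give $Q=G/A$ the images $\bar c_j$ of the classes $c_j$. A word for $Q$ is a *screening word* if all of its lifts to words for $G$, with the same types, are screened.

## 3. Arc complexes

For a simplex $\sigma$, we write $|\sigma|$ for its number of vertices. We use augmented chains, so that $\widetilde H_{-1}(\varnothing)=\mathbb Z$, and $\widetilde H_i=0$ for $i<-1$.

**Definition 3.1** (*Decorated surfaces*). A *decorated surface* is a compact, connected, oriented surface $S$ with non-empty boundary, a finite set $z$ of interior marked points, and a principal $G$-bundle $P$ over $S\smallsetminus z$. Some of the marked points are assigned types, and the holonomy around a point of type $j$ must lie in $c_j$. Write $n(S)$ for the minimum, over $j$, of the number of points of type $j$.

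Let $\mathcal L_j=P\times_Gc_j$, a covering of $S\smallsetminus z$. A connected subsurface is *full* if every $\mathcal L_j$ is connected over it. Any connected subsurface containing a full one is full.

An *arc* is an embedded path from $\partial S$ to a marked point, otherwise avoiding $\partial S\cup z$. The arcs of a *system* are disjoint, except possibly at their initial points. Near a point of type $j$, the holonomy around that point defines a section of $\mathcal L_j$. Transporting it back along an arc gives the *colour* of the arc, which is a point of $\mathcal L_j$ above the initial point. If $P$ is trivialised there, the colour is the holonomy of the *lasso* that follows the arc, encircles its endpoint and returns.

**Definition 3.2** (*The arc complex*). Let $S$ be full. Choose a type $j$, a non-empty finite set $\Delta\subset\partial S$, and a point of $\mathcal L_j$ above each point of $\Delta$. The simplices of $W(S)$ are the isotopy classes of systems of arcs from $\Delta$ to points of type $j$ that have the chosen colours and have full complement.

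Cutting along arcs, or removing discs, produces another decorated surface, in which each point of $\Delta$ has one copy in each sector. By the bigon criterion, the isotopy classes of systems disjoint from a given system are the isotopy classes of systems in the cut surface. We use this throughout. In particular, the link of a simplex $\sigma$ of $W(S)$ is $W(S\smallsetminus\sigma)$, and $n(S\smallsetminus\sigma)\geq n(S)-|\sigma|$.

**Definition 3.3.** The pair $(G,c)$ has *property* $\mathrm C(\lambda)$ if, for every full decorated surface $S$ and all choices in Definition 3.2,
$$\widetilde H_i(W(S))=0\qquad\text{whenever } n(S)\geq\lambda(i+2).$$

Our starting point is the following result.

**Theorem 3.4** ([HW10, Proposition 7.2]). *In a compact, connected surface, the complex of systems of arcs from a non-empty finite subset of the boundary to $n$ interior points is $(n-2)$-connected.*

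If every $c_j$ is a single element, the conditions on colours and fullness are vacuous. Treating the other marked points as holes, we see that $\mathrm C(1)$ holds in this case.

The next lemma is a homological nerve theorem, in the spirit of [MvdK02].

**Lemma 3.5.** *Let $K$ be a simplicial complex whose vertices are partitioned into two sets, spanning the induced subcomplexes $K'$ and $K''$. For simplices $\tau$ of $K'$ and $\sigma$ of $K''$, put $K''_\tau=K''\cap\mathrm{Lk}(\tau)$ and $K'_\sigma=K'\cap\mathrm{Lk}(\sigma)$. Suppose that*

*(a) $\widetilde H_{i-|\tau|}(K''_\tau)=0$ for all $\tau$, including $\tau=\varnothing$;*

*(b) $\widetilde H_{i+1-|\sigma|}(K'_\sigma)=0$ for all $\sigma$ with $|\sigma|\geq2$.*

*Then $\widetilde H_i(K')$ is generated by the images of the groups $\widetilde H_i(K'_v)$, for the vertices $v$ of $K''$.*

*Proof.* Filter the augmented chains of $K$ by the number of vertices in $K'$. Condition (a) says that the graded pieces have no homology in degree $i$, so $\widetilde H_i(K)=0$.

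Now filter by the number of vertices in $K''$, obtaining $F_0\subset F_1\subset\cdots$. Condition (b) says that $H_{i+1}(F_t/F_{t-1})=0$ for $t\geq2$. Hence $H_i(F_1)$ injects into $\widetilde H_i(K)=0$. The connecting map
$$\textstyle\bigoplus_v\widetilde H_i(K'_v)=H_{i+1}(F_1/F_0)\longrightarrow H_i(F_0)=\widetilde H_i(K')$$
is therefore surjective. ∎

The second lemma moves cycles off an arc that ends on an invisible disc. It uses the description by trees of the fibres of a forgetful map, as in [KLS09].

**Lemma 3.6.** *Let $b$ be a disc in the interior of $S$, with full complement, whose boundary holonomy acts trivially on $c$. Let $a$ be an embedded path in $S\smallsetminus(b\cup z)$ from a point $\delta\in\Delta$ to $\partial b$. Form $S'$ by cutting $S\smallsetminus b$ along $a$ and keeping only one of the two copies of $\delta$.*

*Then $S'$ is full. If $\widetilde H_{i-1}$ vanishes for the link of every vertex of $W(S')$, then*
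$$\widetilde H_i(W(S'))\longrightarrow\widetilde H_i(W(S\smallsetminus b))$$
*is an isomorphism.*

*Proof.* Collapse $b$ to a point $e$, obtaining a surface $S_0$ with marked points $z_0=z\smallsetminus b$. The coverings $\mathcal L_j$ extend over $e$. Colours and fullness therefore make sense for arcs in $S_0$ that may cross $e$, and we obtain a complex $W_0$. Forgetting $e$ gives a simplicial map $f\colon W(S\smallsetminus b)\to W_0$, which is injective on each simplex.

The inclusion $S'\subset S_0$ is isotopic to a diffeomorphism, relative to $\Delta$ and $z_0$. So $S'$ is full, and $f$ restricts to an isomorphism $W(S')\cong W_0$. It remains to show that the kernel of $f$ on augmented chains has no homology in degree $i$.

Fix a lift $\tilde e$ of $e$ to the universal cover of $S_0\smallsetminus z_0$. For a simplex $\sigma$ of $W_0$, possibly empty, the lifts of its arcs cut this cover into regions. Let $T_\sigma$ be the dual tree. Its edges above $\alpha\in\sigma$ are indexed by the set $\Lambda_\alpha$ of lifts of the initial point of $\alpha$. Deleting $\alpha$ from $\sigma$ collapses exactly these edges.

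A simplex in $f^{-1}(\sigma)$ determines a vertex of $T_\sigma$, by recording on which side of each lifted arc $\tilde e$ lies. This assignment is equivariant for $\pi_1(S_0\smallsetminus z_0,e)$. That group acts transitively on the vertices, and it acts transitively on $f^{-1}(\sigma)$ by point-pushing, by the isotopy extension theorem. The stabiliser of the vertex determined by a system is the fundamental group of the complement of the system, and pushing $e$ inside this complement fixes the system. So the assignment is a bijection.

The augmented chain complex of $T_\sigma$ is thus an exact sequence
$$0\to\textstyle\bigoplus_{\alpha\in\sigma}\mathbb Z[\Lambda_\alpha]\to\mathbb Z[f^{-1}(\sigma)]\to\mathbb Z\to0,$$
which is natural for face maps. Summing over $\sigma$ identifies the kernel of $f$ with
$$\textstyle\bigoplus_\alpha\mathbb Z[\Lambda_\alpha]\otimes\widetilde C_{*-1}(\mathrm{Lk}_{W_0}(\alpha)).$$
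By hypothesis, this has no homology in degree $i$. ∎

## 4. Neutral clusters

This section proves the following extension principle.

**Proposition 4.1.** *Let $Q=G/A$. If $(Q,\bar c)$ has property $\mathrm C(\lambda)$, with $\lambda\geq1$, and there is a screening word of length $N$, then $(G,c)$ has property $\mathrm C(\lambda+2N)$.*

Fix a screening word $\bar w$ of length $N$. We call a subsurface *$Q$-full* if it is full for the bundle $P/A$. Full subsurfaces are $Q$-full.

**Definition 4.2** (*The complex of clusters*). A *neutral cluster* is a disc in the interior of $S$ whose boundary avoids $z$ and has holonomy acting trivially on $c$. We require it to contain at most $N$ marked points, including one of each type.

Let $S$ be full. Fix $o\in\partial S$ and a trivialisation of $P$ at $o$. Let $\phi$ be a system of arcs from $o$ to untyped marked points, with $Q$-full complement. The simplices of $Y(S,\phi)$ are the isotopy classes of collections $\tau$ of disjoint neutral clusters, disjoint from $\phi$, such that $S\smallsetminus\tau$ is full and $S\smallsetminus(\tau\cup\phi)$ is $Q$-full.

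When we add arcs to $\phi$, their endpoints are understood to lose their types. Adding arcs gives a subcomplex of $Y(S,\phi)$.

**Lemma 4.3.** *Put $\mu=\lambda+N$. If $n(S)\geq\mu(i+2)$, then $\widetilde H_i(Y(S,\phi))=0$.*

*Proof.* We use induction on $i\geq-1$, for all $S$ and $\phi$ at once.

*Adding one arc.* Let $\phi'$ be obtained from $\phi$ by adding fewer than $N$ arcs, and suppose that its complement is $Q$-full. At least $n'=n(S)-N+1$ points of each type remain.

Given $y\in\bar c_j$, let $K''$ be the arc complex for $Q$ of $S\smallsetminus\phi'$, with type $j$ and colour $y$, whose arcs leave $o$ after all those of $\phi'$ in the linear order at $o$. Let $K'=Y(S,\phi')$. Define $K$ by declaring $\tau\cup\sigma$ to be a simplex if $\tau$ and $\sigma$ can be realised disjointly, with $S\smallsetminus(\tau\cup\phi'\cup\sigma)$ being $Q$-full.

We check the hypotheses of Lemma 3.5. The complex $K''_\tau$ is an arc complex for $Q$ on a $Q$-full surface with at least $n'-N|\tau|$ points of each type. For $|\tau|\leq i+1$, this number is at least $\lambda(i+2)$, so (a) follows from $\mathrm C(\lambda)$. For larger $\tau$, (a) is vacuous. Next, $K'_\sigma=Y(S,\phi'\cup\sigma)$. Since $\mu\geq N+1$, we have
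$$n'-|\sigma|\geq\mu(i+3-|\sigma|)\qquad\text{for }|\sigma|\geq2,$$
so (b) follows from the inductive hypothesis.

Thus $\widetilde H_i(Y(S,\phi'))$ is generated by the images of the groups $\widetilde H_i(Y(S,\phi'\cup\alpha))$, where $\alpha$ has colour $y$ in $Q$.

*Coning off.* Apply this $N$ times, letting $y$ run through the entries of $\bar w$. We find that $\widetilde H_i(Y(S,\phi))$ is generated by the images of groups $\widetilde H_i(Y(S,\phi\cup\psi))$, where the colours of the $N$ arcs of $\psi$ form a lift of $\bar w$.

Let $B$ be a thin disc neighbourhood of $\psi$. Hurwitz moves correspond to changing the system of arcs inside $B$. Since $\bar w$ is a screening word, the interior of $B$ contains a neutral cluster $b$, disjoint from $\phi$, such that the holonomies of $B$ and of $B\smallsetminus b$ induce the same group of permutations of $c$.

Let $\tau$ be a simplex of $Y(S,\phi\cup\psi)$, possibly empty. We may realise it outside $B$. By van Kampen's theorem and the choice of $b$, the surface $S\smallsetminus(\tau\cup b)$ is full. The surface $S\smallsetminus(\tau\cup b\cup\phi)$ is $Q$-full, because it contains $S\smallsetminus(\tau\cup B\cup\phi)$.

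So $Y(S,\phi\cup\psi)$ lies in the link of the vertex $b$ of $Y(S,\phi)$. Its inclusion is therefore zero on reduced homology. ∎

*Proof of Proposition 4.1.* Put $\nu=\lambda+2N$. We prove, by induction on $i\geq-1$ and for all $S$ at once, that $\widetilde H_i(W(S))=0$ when $n(S)\geq\nu(i+2)$.

Take $K'=W(S)$ and $K''=Y(S,\varnothing)$. Declare $\tau\cup\sigma$ to be a simplex of $K$ if the two can be realised disjointly with full complement.

Then $K''_\tau=Y(S\smallsetminus\tau,\varnothing)$, and $n(S)-|\tau|\geq\mu(i+2-|\tau|)$. So Lemma 4.3 gives condition (a) of Lemma 3.5. Also $K'_\sigma=W(S\smallsetminus\sigma)$. Since $\nu\geq2N$, we have
$$n(S)-N|\sigma|\geq\nu(i+3-|\sigma|)\qquad\text{for }|\sigma|\geq2,$$
so the inductive hypothesis gives (b). It therefore suffices to show that
$$\widetilde H_i(W(S\smallsetminus b))\longrightarrow\widetilde H_i(W(S))\tag{4.1}$$
is zero for every neutral cluster $b$ with full complement.

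Let $j$ be the type used to define $W(S)$. Choose an embedded path $a$ in $S\smallsetminus(b\cup z)$ from some $\delta\in\Delta$ to $\partial b$. Continue it inside $b$ to a point of type $j$, obtaining an arc $\alpha$.

Pushing $b$ round a loop replaces $a$ by another embedded path. Since the holonomy around $\partial b$ acts trivially, this changes the colour of $\alpha$ by the monodromy of $\mathcal L_j$ along that loop. As $S\smallsetminus b$ is full, we may arrange that $\alpha$ has the colour prescribed at $\delta$.

Form $S'$ from $a$ as in Lemma 3.6. The link of a vertex of $W(S')$ is the arc complex of a full surface with at least $n(S)-N-1\geq\nu(i+1)$ points of each type. Its $\widetilde H_{i-1}$ vanishes by induction. Lemma 3.6 now shows that every class in the domain of (4.1) comes from $W(S')$.

For a simplex $\tau$ of $W(S')$, possibly empty, the complement of $\tau\cup\alpha$ in $S$ contains the full surface $S'\smallsetminus\tau$. Hence $W(S')$ lies in the link of the vertex $\alpha$ of $W(S)$, and (4.1) is zero. ∎

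## 5. Stabilisation maps and resolutions

We return to Notation 2.1.

**Stabilisation maps.** Fix $x\in c_j$ and a loop $\gamma\colon S^1\to X$ representing it. Attach the square $D\times[0,1]$ to $M$ along $D\times\{0\}$, extend $\xi$ trivially, and place a particle at the centre of the square.

Choose a map $\theta$ from the punctured square to $S^1$ with winding number one around the particle. We require it to be constant at the basepoint on $D\times\{0,1\}$ and on one fixed other side. Extend sections by $\gamma\circ\theta$. After identifying the enlarged surface with $M$, this is the stabilisation map of [PT21, §7].

Fix the $n_l$ for $l\neq j$. Write $\mathcal M(k)$ for $\mathrm C\Gamma^{\mathrm{tr}}_{\mathbf n}(M;\xi)$ with $n_j=k$, and write $t\colon\mathcal M(k-1)\to\mathcal M(k)$ for the stabilisation map.

**Proposition 5.1.** *Suppose that $(G,c)$ has property $\mathrm C(\lambda)$, with $\lambda\geq3$. If $k$ and all the other $n_l$ are at least $\lambda(i+2)$, then $t$ induces an isomorphism $H_i(\mathcal M(k-1))\to H_i(\mathcal M(k))$.*

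We use a version of the canonical resolution of [Kra19]. A pair $(z,s)\in\mathcal M(k)$ makes $M$ into a full decorated surface, with $P$ the pullback along $s$ of the universal cover of $E$. Let $W(z,s)$ be its arc complex for type $j$, with $\Delta=\{*\}$ and colour $x$. The arcs of each simplex are ordered by their directions at $*$.

**Definition 5.2** (*The resolution*). For a vertex $\alpha$ of $W(z,s)$, let $P_\alpha$ be the space of pairs $(\ell,h)$, where $\ell$ is a based loop in $M\smallsetminus z$ homotopic to the lasso of $\alpha$, and $h$ is a path in $\Omega E$ from $s\circ\ell$ to $\gamma$. This space is non-empty, because $\alpha$ has colour $x$.

A point of $R_p$ consists of a pair $(z,s)\in\mathcal M(k)$, a $p$-simplex $\sigma$ of $W(z,s)$, and a point of $\prod_{\alpha\in\sigma}P_\alpha$. The choices of $\sigma$ are topologised as a covering space of $\mathcal M(k)$. Forgetting arcs makes $R_\bullet$ into a semi-simplicial space, augmented over $R_{-1}=\mathcal M(k)$. The maps $R_p\to R_{-1}$ are fibrations.

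**Lemma 5.3.** *There are weak equivalences $\iota_p\colon\mathcal M(k-p-1)\to R_p$, with $\iota_{-1}=\mathrm{id}$, such that $d\circ\iota_p\simeq\iota_{p-1}\circ t$ for every face map $d$.*

*Proof.* Stabilise $p+1$ times, and let $B$ be the rectangle that has been added. It carries a circle-valued field. Choose arcs in $B$ from the new basepoint to the new particles, and lassos for these arcs. Choose also homotopies from the images of the lassos to the identity loop of $S^1$. Composing these homotopies with $\gamma$ defines $\iota_p$.

The domain fibres over configuration space. The target fibres over the space of configurations equipped with an isotopy class of systems of $p+1$ arcs. The induced map of bases is a weak equivalence, because the surface braid group acts transitively on these systems, with stabiliser the braid group of the remaining points.

In a fibre, the loops $\ell$ range over contractible spaces, so we may fix them. The enlarged punctured surface is homotopy equivalent to the wedge of the original one with these loops, over which $\xi$ is trivial. A section on it thus amounts to a section on the original surface, together with $p+1$ points of $\Omega X$. The homotopy fibre of $\Omega X\to\Omega E$ over $\gamma$ is $\Omega^2M\simeq*$. Hence these points and the paths $h$ form a contractible space of choices. Finally, the complement of the arcs is full exactly when the original section is transitive. So $\iota_p$ is a weak equivalence.

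For the face maps, consider the space $T$ of the following data:

- $p+1$ particles in $B$;
- a circle-valued field with the same boundary conditions and winding number one at each particle;
- an isotopy class of systems of $p$ arcs, with loops and homotopies as above.

The braid group acts transitively on the systems of arcs, and the fields, loops and homotopies form contractible spaces. So $T$ is path-connected. Gluing defines a map $\mathcal M(k-p-1)\times T\to R_{p-1}$. Both $d\circ\iota_p$ and $\iota_{p-1}\circ t$ are restrictions of this map to points of $T$. ∎

**Lemma 5.4.** *Under the hypotheses of Proposition 5.1, the homotopy fibres of $\|R_\bullet\|\to\mathcal M(k)$ have vanishing reduced homology in degrees $\leq i$.*

*Proof.* By [ERW19, Lemma 2.14], the homotopy fibre over $(z,s)$ is the realisation of the levelwise fibres $\coprod_\sigma\prod_{\alpha\in\sigma}P_\alpha$.

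Choose a point in each $P_\alpha$, which splits its normalised chains as $\mathbb Z\oplus\bar C_\alpha$. By the Eilenberg–Zilber theorem, the reduced homology of the realisation is computed by
$$\bigoplus_\tau\Bigl(\bigotimes_{\alpha\in\tau}\bar C_\alpha\Bigr)\otimes\widetilde C_{*-|\tau|}(\mathrm{Lk}(\tau)),$$
where $\tau$ runs over the simplices of $W(z,s)$, including the empty one. Each $\bar C_\alpha$ is a complex of free groups in non-negative degrees. Property $\mathrm C(\lambda)$ shows that $\mathrm{Lk}(\tau)$ has no reduced homology in degrees $\leq i-|\tau|$. The lemma follows. ∎

*Proof of Proposition 5.1.* We use induction on $i$. By Lemma 5.3, the spectral sequence of the augmented resolution has
$$E^1_{p,q}=H_q(\mathcal M(k-p-1)),\qquad p\geq-1.$$
The differential $d^1$ leaving $E^1_{p,q}$ is $t_*$ for even $p$, and zero for odd $p$. By Lemma 5.4, $E^\infty_{p,q}=0$ for $p+q\leq i$.

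Suppose that $q<i$ and $p\leq i-q+2$. Since $\lambda\geq3$, we have $k-p\geq\lambda(q+2)$. By induction, $d^1$ is then an isomorphism if $p$ is even. Hence $E^2_{p,q}=0$ for $q<i$ and $p+q\leq i+1$.

No higher differential can therefore enter or leave $E^2_{-1,i}$ or $E^2_{0,i}$, so both groups vanish. They are the cokernel and the kernel of $t_*$ in degree $i$. ∎

## 6. Screening and stability

We can now prove the main results. Recall that $\bar G$ is the image of $G$ in the group of permutations of $c$.

**Theorem 6.1.** *If $\bar G$ is virtually polycyclic and a neutral word exists, then $(G,c)$ has property $\mathrm C(\lambda)$ for some $\lambda\geq3$. Consequently, the stabilisation maps are isomorphisms on $H_i(-;\mathbb Z)$ for $\min\mathbf n\geq\lambda(i+2)$.*

*If $c$ is one finite class, whose elements have order $m$ in $\bar G$, one may take $\lambda=2m|c|+3$.*

This is Theorem A. The remaining ingredient is a supply of screening words.

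**Proposition 6.2.** *Let $Q=G/A$, and let $u$ be a word containing every type, with $|u|\in A$. Write $\bar u$ for its image in $Q$, and $F\leq Q$ for the subgroup generated by the entries of $\bar u$. Suppose that one of the following holds:*

*(i) $A$ is finite;*

*(ii) $A$ acts trivially on $c$;*

*(iii) $A$ is abelian with $d$ generators, and some element of the augmentation ideal $I\subset\mathbb ZF$ acts on $A$ as multiplication by an integer $e\geq1$.*

*Then the $L$-fold concatenation $\bar u^L$ is a screening word for some $L$. In case (iii), one may take $L=de+e^d+3$.*

*Proof of Theorem 6.1.* First let $c$ be one finite class. In any word of length $m|c|+1$, some element occurs $m+1$ times. Bring these entries together by passing them over the others. The first $m$ of them form a neutral subword, whose deletion does not change the group generated. So the word of this length for the trivial quotient is a screening word. Theorem 3.4 and Proposition 4.1 give $\mathrm C(2m|c|+3)$.

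In general, let $C$ be the kernel of $G\to\bar G$. Choose a series of normal subgroups of $G$,
$$G=G_0\supset G_1\supset\dots\supset G_{l-1}=C\supset G_l=1,$$
in which each factor above $C$ is either finite, or free abelian of finite rank and rationally irreducible as a $G$-module. This is possible because $\bar G$ is virtually polycyclic.

Every subgroup of $\bar G$ is finitely generated, and every element of $c$ occurs in some conjugate of a given neutral word. By concatenating finitely many such conjugates, we obtain a neutral word $u$ whose entries generate the same subgroup of $\bar G$ as $c$ does.

We claim that Proposition 6.2 applies to each factor $A=G_h/G_{h+1}$, in the group $G/G_{h+1}$. The last factor satisfies (ii), and the finite ones satisfy (i). For any other factor, $F$ is the image of $\langle c\rangle$, so it is normal in $G/G_h$. The fixed space of $F$ in $A\otimes\mathbb Q$ is thus everything or zero. In the first case, (ii) holds.

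In the second case, Clifford's theorem shows that $A\otimes\mathbb Q$ is a semisimple $F$-module with no trivial summand. The image of $\mathbb QF$ in $\mathrm{End}(A\otimes\mathbb Q)$ is then a semisimple algebra, all of whose simple modules occur in $A\otimes\mathbb Q$. None of them is trivial, so $I\otimes\mathbb Q$ surjects onto this algebra. Clearing denominators gives (iii).

The trivial group has property $\mathrm C(1)$. Applying Proposition 4.1 to each factor in turn gives $\mathrm C(\lambda)$ for $G$, with $\lambda\geq3$. Stability follows from Proposition 5.1. ∎

*Proof of Proposition 6.2.* A lift of $\bar u^L$ is a sequence of *blocks* $C_0,\dots,C_{L-1}$. Each block lifts $\bar u$ and has product in $A$.

In case (i), there are only finitely many possible blocks. For large $L$, one of them occurs $|A|+1$ times, and we bring these copies together by passing them over the others. The first $|A|$ copies have product $1$, and deleting them does not change the group generated.

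In case (ii), take $L=2$. The first block is neutral, and its entries act on $c$ exactly as those of the second do.

For case (iii), write $A$ additively. Let $\mathcal O$ be the set of lifts of $\bar u^L$ in one Hurwitz equivalence class. Passing one block over another conjugates the latter by an element of $A$. Within $\mathcal O$, we may therefore permute the products of the blocks arbitrarily.

*Step 1: elementary operations.* Let $C$ and $C'$ be distinct blocks other than $C_0$. We claim that, within $\mathcal O$, any element of $I\cdot|C|$ can be added to $|C'|$, without changing the product of any other block except $C_0$.

To *send $C$ round* an entry $g$ outside it, carry $C$ under the intervening entries, pass it over $g$, and bring it back under $g$ and the intervening entries. We also allow the inverse operation. Only $C$ and $g$ change. The entry $g$ is conjugated by $\pm f|C|$, where $f\in F$ depends only on the positions and the direction, and the two directions give opposite signs. The block $C$ is conjugated by an element whose image in $Q$ is a conjugate of $\bar g^{\pm1}$.

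If $g$ is the $k$-th entry of $C_0$, that image is $t_k^{-1}\bar u_k^{\pm1}t_k$, where $t_k$ is the product of the entries of $\bar u$ after the $k$-th. These elements generate $F$. By sending $C$ round entries of $C_0$, we can therefore conjugate $C$ by an element with any prescribed image in $F$. The entries of $C_0$ change only by elements of $A$.

Now do this, then send $C$ round an entry $g$ of $C'$, and finally use $C_0$ again so that the total element conjugating $C$ lies in $A$. We are back in $\mathcal O$, and $|C|$ is unchanged. Repeating the procedure, we can conjugate $g$ by any element $b\in\mathbb ZF\cdot|C|$.

Put $\pi_k=\bar u_1\cdots\bar u_k$. Conjugating the $k$-th entry of $C'$ by $b$ adds $(\pi_{k-1}-\pi_k)b$ to $|C'|$. The $\pi_k$ generate $F$, so the elements $\pi_{k-1}-\pi_k$ generate $I$ as a right ideal. This proves the claim. In particular, we can add any multiple of $e|C|$ to $|C'|$.

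*Step 2: collecting generators.* Put $s=de+1$. Choose a word in $\mathcal O$ for which the subgroup
$$U=\langle|C_1|,\dots,|C_s|\rangle\leq A$$
is maximal; this is possible because $A$ is Noetherian. We claim that

$(\star)$ in every word of $\mathcal O$ with this same subgroup $U$, we have $|C_l|\in U$ for all $l>s$.

Suppose not. Then $s+1$ of the products, say $a_1,\dots,a_{s+1}$, generate a subgroup $V\supsetneq U$. For each prime $p\mid e$, at most $d$ of them are needed to generate $V/pV$. After permuting blocks, we may thus assume that $a_1,\dots,a_s$ generate $V/eV$, and that they are the products of $C_1,\dots,C_s$. It follows that $a_1,\dots,a_s,ea_{s+1}$ generate $V$.

The group generated by $a_1,\dots,a_s$ needs at most $d<s$ generators. By the Smith normal form, there is a relation $\sum v_ka_k=0$ whose coefficients have greatest common divisor $1$. Choose integers $m_k$ with $\sum v_km_k=1$. Using Step 1, replace each $a_k$, for $k\leq s$, by $a_k'=a_k+m_kea_{s+1}$. Then $\sum v_ka_k'=ea_{s+1}$, so $a'_1,\dots,a'_s$ generate $V$. This contradicts maximality and proves $(\star)$.

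*Step 3: a neutral subword.* There are $e^d+1$ blocks after $C_s$, and $|U/eU|\leq e^d$. By $(\star)$, some non-empty run of consecutive blocks among the first $e^d$ of these has product in $eU$. Apply Step 1, with $C$ running through $C_1,\dots,C_s$, to make this product trivial. The subgroup $U$ is unchanged. The run is now a neutral subword $w'$, and at least one block follows it.

*Step 4: the subword is redundant.* Let $C=(v,y)$ and $C'=(v',y')$ be adjacent blocks after $C_s$, where the initial subwords $v$ and $v'$ have the same length. We have equivalences
$$(v,y,v',y')\sim(v,v',y',y_1)\sim(v_1,v,y',y_1)\sim(v_1,y_2,v,y').$$
In the first, $C'$ passes over $y$. In the second, $v$ passes over $v'$, and we then apply a full twist to the conjugated copy of $v'$. This restores its image in $Q$, because $v$ and $v'$ have the same product in $Q$. In the third, the subword $(v,y')$, whose product lies in $A$, passes over $y_1$.

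The result lies in $\mathcal O$ and has the same subgroup $U$. By $(\star)$, both $|v||y'|$ and $|v'||y'|$ lie in $U$. Hence $|v||v'|^{-1}\in U$.

This holds for initial subwords of every length. So the entries of $C$ lie in the group generated by $U$ and the entries of $C'$. Apply this along the run $w'$, from right to left. Every entry of $w'$ lies in the group generated by the entries of $C_1,\dots,C_s$ and of the block following $w'$. The word is therefore screened. ∎

**Remark 6.3** (*Uniform ranges*). In case (iii), the constants depend only on $d$, $e$ and the length of $u$. In Example 1.3, the quotient $Q=\{\pm1\}$ has property $\mathrm C(1)$. Take $u=(x,x)$. Since $2$ is invertible on $A$, we may take $e=1$. Then $L=d+4$ and $N=2d+8$, which gives $\lambda=4d+17$.

**The stable homology.** The *rack space* $Bc$ of [FRS95] has one $k$-cube for each word of length $k$. Its faces delete an entry, with or without conjugating the preceding entries by it. Counting types defines the multidegree $\pi_1(Bc)\to\mathbb Z^r$.

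Let $\mathrm{Hur}$ be the topological monoid of all Hurwitz spaces for $(G,c)$, connected or not. We use two facts from [RW20, §§5.1–5.2], neither of which requires $G$ to be finite. First, a word with product $1$ is central in $H_*(\mathrm{Hur})$. Second, group completion gives
$$H_*(\mathrm{Hur})[\pi_0^{-1}]\cong H_*(\Omega Bc).\tag{6.1}$$

**Theorem 6.4.** *Let $G$ be virtually polycyclic and generated by the distinct classes $c_1,\dots,c_r$. Suppose that some word containing every type has product $1$. For $\min\mathbf n\geq\lambda(i+2)$, we have $H_i(\mathrm{CHur}^c_{G,\mathbf n})\cong H_i(\Omega_{\mathbf n}Bc)$.*

*In this range, each component has the homology of $\Omega^2_0Z$. Here $Z$ is a simply-connected space for which there is a long exact sequence*
$$\cdots\to H_k(G)\to H_k(Z)\to\textstyle\bigoplus_jH_{k-2}(Z_G(x_j))\to H_{k-1}(G)\to\cdots,\tag{6.2}$$
*where $Z_G(x_j)$ is the centraliser of an element $x_j\in c_j$. The homology groups of $\Omega_0^2Z$ are finitely generated.*

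*Proof.* Concatenating conjugates of the given word, we obtain a word $u$ with product $1$ that contains every type and generates $G$. Multiplication by $u$ takes $\mathrm{Hur}$ into the connected Hurwitz spaces. So the ring $H_*(\mathrm{Hur})[u^{-1}]$ is the colimit of their homology along $u$.

By Theorem 6.1, right multiplication by each $x\in c$ is bijective on this ring. Thus $x$ is invertible in it, and the ring is the localisation (6.1). Applying Theorem 6.1 once more gives the first assertion.

Let $\hat B\to Bc$ be the connected covering with deck group $G$. Its cubes are the pairs $(g;w)$, with $g\in G$ and $w$ a word. As in [Cla11], it is a topological monoid under
$$(g;w)(h;w')=(gh;\,h^{-1}wh,\,w').$$
Let $Z$ be its classifying space. Then $Z$ is simply connected, and $\Omega_0Bc=\Omega_0\hat B\simeq\Omega^2_0Z$.

The cellular chain algebra $R$ of $\hat B$ is the tensor algebra over $\mathbb ZG$ on the bimodule $V=\mathbb Z[G\times c]$. This bimodule lies in degree one, is free on each side, and satisfies $dV\subset\mathbb ZG$. There is therefore an exact sequence of differential graded bimodules
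$$0\to R\otimes_GV\otimes_GR\to R\otimes_GR\to R\to0.$$
Take the derived tensor product over $R$ with $\mathbb Z$ on both sides. The three terms then compute $H_{*-1}(G;\mathbb Z[c])$, $H_*(G)$ and $H_*(Z)$. With Shapiro's lemma, this gives (6.2).

Virtually polycyclic groups have finitely generated homology groups, so the same is true of $Z$. By Serre's finiteness theorem, it is also true of $\Omega^2_0Z$. ∎

This proves Theorem B. A description of the group completion of Hurwitz spaces by a double loop space first appeared in the withdrawn preprint [EVW12], which we have not used.

**Example 6.5.** Let $G=\mathbb Z[\zeta_6]\rtimes\langle\zeta_6\rangle$ be the wallpaper group $p6$. The rotations through $\pi/3$ form a single generating class $c$. Their centralisers are finite, and $G$ has the rational homology of $S^2$. By (6.2), the space $Z$ is rationally $S^2\vee S^2$. In the stable range, each component of the Hurwitz space therefore has the rational homology of $\Omega^2_0(S^2\vee S^2)$. For instance, its first Betti number is $3$.

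Finally, we show that the hypothesis on $\bar G$ cannot be dropped.

**Proposition 6.6.** *Let $G$ be a finitely generated group that is generated by one conjugacy class $c$, and suppose that some non-empty word has product $1$. If $G$ admits an unbounded quasimorphism, then $\mathrm{CHur}^c_{G,n}\to\mathrm{CHur}^c_{G,n+1}$ fails to be surjective on $H_0$ for infinitely many $n$.*

*Proof.* We may assume that the quasimorphism $\varphi$ is homogeneous, and hence constant on $c$. Let $\delta$ be its defect.

Suppose that stabilisation by $x$ is surjective on $H_0$ for all $n\geq n_0$. Then every generating word $w$ of length $n\geq n_0$ is equivalent to one that ends in $n-n_0$ copies of $x$. Consequently,
$$\bigl|\varphi(|w|)-n\varphi(x)\bigr|\leq n_0\delta.$$
As before, there is a generating word $u$ with product $1$. Applying the inequality to the powers of $u$ shows that $\varphi(x)=0$.

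The inverse of each element of $c$ is the product of a word, so every element of $G$ is the product of a word. After appending copies of $u$, that word is generating and has length at least $n_0$. Hence $|\varphi|\leq n_0\delta$ on all of $G$, which is a contradiction. ∎

Unbounded quasimorphisms exist on non-elementary hyperbolic groups [EF97] and on the mapping class groups of closed surfaces of genus at least two [BF02]. In the latter groups, the non-separating Dehn twists form a generating class and satisfy a positive relation.

**Remark 6.7** (*The hypotheses of Theorem 6.1*). We do not know whether a neutral word is necessary. The simplest case not covered is $G=\mathbb Z^2\rtimes\mathbb Z$, with hyperbolic monodromy, when all particles have charge mapping to $1\in\mathbb Z$. No neutral clusters then exist, and the argument of §4 cannot start. We also make no claim that our ranges are optimal.
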